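\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hol}{\operatorname{hol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{formula}[theorem]{Formula}
\theoremstyle{definition}
\newtheorem{Convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Siegel--Veech densities of arbitrary configurations]
{Arbitrary Configurations of Saddle Connections:\\
Bordered Flat Surfaces and the Siegel--Veech Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

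\begin{abstract}
Eskin, Masur and Zorich expressed the frequency of a configuration of
homologous saddle connections through the volumes of strata of Abelian
differentials. We remove the assumption that the saddle connections are
homologous. They may have different directions and may cross each other.

The Siegel--Veech constant then becomes a function of the holonomy
vectors $v_1,\dots,v_n$. We prove that for
$\sum_{i<j}|v_i\wedge v_j|<1$ this function is a finite combination of
products of volumes, divided by the volume of the ambient stratum, with
piecewise rational coefficients. The bound $1$ is optimal. For two
saddle connections the function is a polynomial in $v_1\wedge v_2$ with
coefficients in $\Q[\pi^{-2}]$. The coefficients are found from a
recursion for the volumes of moduli spaces of flat surfaces with
polygonal boundary.
\end{abstract}

\maketitle

\part*{Introduction}

\section{Configurations of Saddle Connections}

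On a flat torus of unit area the holonomy vectors $v,w$ of two
nonparallel closed geodesics span a parallelogram of integer area
$|v\wedge w|$. On a generic flat surface of higher genus two saddle
connections can span an arbitrarily small area. One would like to know
how often each value occurs, and to answer the same question for
triangles and for larger collections of saddle connections.

\subsection{Homologous Saddle Connections}

Let $\cH$ be a connected component of a stratum of Abelian
differentials, of genus $g$ and complex dimension $d$. The zeroes are
named, and marked points are allowed. Let $\cH_1$ be the hypersurface of
unit area. We normalize measures as in \cite{EMZ}. If $\nu$ is the
Lebesgue measure in period coordinates and $A$ is the area, then
\begin{equation}\label{eq:cone}
d\nu=\tfrac12A^{d-1}\,dA\,d\vol .
\end{equation}

By the formula of Veech \cite{V}, the holonomy vectors of a
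configuration $\cC$ of homologous saddle connections have a constant
mean density $c(\cC)$ in the plane. Eskin and Masur \cite{EM} showed
that this constant governs the counting on almost every surface. The
main theorem of Eskin, Masur and Zorich \cite{EMZ} evaluates it:
\begin{equation}\label{eq:EMZ}
c(\cC)=M\cdot\frac{\Vol(\cH_1(\alpha'))}{\Vol(\cH_1(\alpha))}.
\end{equation}
Here $M$ is an explicit rational number, and $\cH(\alpha')$ is the
stratum of the possibly disconnected surfaces obtained by collapsing the
configuration. There is a similar formula for every component of a
disconnected stratum.

This theorem has been extended to quadratic differentials \cite{MZ,G}
and to cylinders of prescribed area \cite{Vo,BG}. Chen, M\"oller,
Sauvaget and Zagier \cite{CMSZ} summed the constants for saddle
connections joining two given zeroes, and large genus limits are found
in \cite{A,CMSZ}. All these results concern parallel saddle connections.

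Less is known about several directions. Masur and Smillie \cite{MS} and
Dozier \cite{D} bounded the measure of surfaces with several short
saddle connections. Masur, Rafi and Randecker \cite{MRR} studied their
joint distribution in the large genus limit. Athreya, Cheung and Masur
\cite{ACM} proved that pairs of holonomy vectors define a locally finite
measure, and asked what this measure is for a stratum. Athreya,
Fairchild and Masur \cite{AFM} proved quadratic asymptotics for pairs
with bounded $|v\wedge w|$. The constants are known for Veech surfaces
and for certain torus covers \cite{BF,GF}. Gottlieb Fenves \cite{GF}
notes that it is unclear whether they can be described through
degenerations, as in \eqref{eq:EMZ}.

\subsection{General Configurations}

Let $\gamma_1,\dots,\gamma_n$ be distinct saddle connections on
$S\in\cH$, each with an orientation. Their \emph{configuration} $\cC$
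consists of two pieces of data. The first is the class of
$(S,\gamma_1,\dots,\gamma_n)$ under homeomorphisms preserving
orientations and the names of the zeroes. The second is the list of
integer parts $\lfloor\theta/2\pi\rfloor$ of the angles $\theta$ between
consecutive saddle connections at the zeroes.

The vector $v=(\hol\gamma_1,\dots,\hol\gamma_n)$ lies in the subspace
$V_\cC\subset\C^n$ defined by the homological relations among the
$\gamma_i$. We normalize the Lebesgue measure $dv$ on $V_\cC$ by its
integer points. The \emph{Siegel--Veech measure} $\mu_\cC$ is defined by
$$
\frac1{\Vol(\cH_1)}\int_{\cH_1}\
\sum_{(\gamma_1,\dots,\gamma_n)\text{ of type }\cC}f(v)\ d\vol
=\int_{V_\cC}f\,d\mu_\cC ,\qquad f\ge0 .
$$

\section{Siegel--Veech Densities and Their Arithmetic}

A \emph{volume product} of genus $h$ is a product of the volumes of
finitely many connected components of strata whose genera add up to $h$.
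The empty product equals $1$. Every volume product of genus $h$ is a
rational multiple of $\pi^{2h}$, see \cite{EO,EOP,AEZ}. A function is
\emph{piecewise rational} if its domain is a finite union of
semialgebraic sets, on each of which it is a rational function over $\Q$
of the real coordinates. Put
$$
Z(v)=\sum_{i<j}|v_i\wedge v_j| .
$$

\begin{theorem}\label{th:main}
For every component $\cH$ of every stratum and every configuration
$\cC$, the measure $\mu_\cC$ has in the domain $Z(v)<1$ the density
\begin{equation}\label{eq:main}
\rho_\cC(v)=\sum_P R_P(v)\,\frac{P}{\Vol(\cH_1)} .
\end{equation}
Here $P$ runs over finitely many volume products of genus at most $g$.
The $R_P$ are piecewise rational functions, given by a finite recursion.
The statement is false if $Z(v)<1$ is replaced by $Z(v)<c$ with any
$c>1$.
\end{theorem}

For homologous saddle connections $Z$ vanishes identically, and the
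density is constant. The constants \eqref{eq:EMZ} count maximal
homologous collections, and are obtained from these densities by
inclusion--exclusion. In the next case there is only one piece for each
orientation, and there are no denominators.

\begin{theorem}\label{th:two}
Suppose that $\dim_\C V_\cC=2$ and that $v_1,v_2$ are coordinates on
$V_\cC$. In the domain $Z(v)<1$, $t=v_1\wedge v_2>0$, the density
$\rho_\cC$ is a polynomial in $t$ of degree at most $d-3$, with
coefficients in
$$
\Q+\Q\pi^{-2}+\dots+\Q\pi^{-2g}.
$$
\end{theorem}

The constants \eqref{eq:EMZ} always lie in $\Q$ or in $\Q\pi^{-2}$.
Higher powers do occur here: one pair of saddle connections in $\cH(2)$
has density $40(1+t)/\pi^2-480t/\pi^4$. Summing over all configurations
of pairs gives a partial answer to the question of \cite{ACM}.

\begin{corollary}\label{cor:pairs}
There is a polynomial $\rho$ of degree at most $d-3$ such that
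$$
\frac1{\Vol(\cH_1)}\int_{\cH_1}\sum_{\gamma_1,\gamma_2}
f(\hol\gamma_1,\hol\gamma_2)\,d\vol
=\int_{\C^2}f(v,w)\,\rho(|v\wedge w|)\,dv\,dw
$$
for every Borel function $f\ge0$ vanishing outside
$\{0<|v\wedge w|<1\}$. The sum is over all pairs of oriented saddle
connections. If holonomy vectors are counted without multiplicity, the
same holds, with another polynomial, in the domain
$0<|v\wedge w|<p^{-2}$. Here $p$ is the largest number of homologous
saddle connections on a surface in $\cH$.
\end{corollary}

\begin{remark}
Unlike \eqref{eq:EMZ}, our answer is a recursion and not a closed
formula. The coefficients of $\rho$ in Corollary~\ref{cor:pairs} are
convergent series over infinitely many configurations, and we do not sum
these series.
\end{remark}

\section{Method of Evaluation and Reader's Guide}

We cut the surface along the configuration and study the volume of the
space of bordered surfaces with prescribed edges. This is in the spirit
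of Mirzakhani's work on hyperbolic surfaces \cite{Mi}. Volume elements
for translation surfaces with boundary were considered by Nguyen
\cite{N}.

When the vertices of a bordered surface move with constant velocities,
volume is gained or lost only where a vertex touches an edge. The
surfaces with such a contact are simpler bordered surfaces. If some
boundary component has nonzero holonomy, translating it changes the area
at a known rate, and the contacts determine the volume. Otherwise the
whole boundary can be shrunk to points, and the volumes of strata
appear.

In Part~1 we estimate volumes (Section~\ref{s:bordered}) and describe
the two degenerations (Sections~\ref{s:contacts} and~\ref{s:shrink}). In
Part~2 we derive the recursion (Section~\ref{s:recursion}), return to
closed surfaces (Section~\ref{s:closed}) and give examples
(Section~\ref{s:examples}).

\part{Flat Surfaces with Polygonal Boundary}

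\section{Local Coordinates and Volume Estimates}\label{s:bordered}

\subsection{Bordered Surfaces}

A \emph{bordered surface} is a compact translation surface $Y$, possibly
disconnected or empty, each component of which has boundary. It comes
with a finite set $\Sigma$ of \emph{vertices}, which contains the
conical points and divides the boundary into straight \emph{edges}. The
angle at a boundary vertex may be any positive number. Vertices and
edges are named, and an edge is oriented so that $Y$ lies on its left.
We reserve the term saddle connection for segments running through the
interior. We write $a=a(Y)$ for the area. The genus of $Y$ is the sum of
the genera of its components.

Such a surface can be triangulated by edges and saddle connections, so
the periods in $H^1(Y,\Sigma;\C)$ are local coordinates. Fixing the edge
vectors leaves an affine space over $N\otimes\C$, where
$$
N=H^1(Y,\partial Y\cup\Sigma;\R).
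$$
We call $m=\dim N$ the \emph{rank}. Let $\nu$ be the Lebesgue measure on
this affine space, normalized by the integer lattice. For $m=0$ it is
the counting measure.

Consider a simple arc which meets $\partial Y\cup\Sigma$ exactly at its
ends. If it separates its component of $Y$, its class in
$H_1(Y,\partial Y\cup\Sigma)$ is zero. Otherwise some closed curve
crosses it once, its class is primitive, and we call it
\emph{essential}.

The holonomy of a separating saddle connection is, up to sign, a sum of
distinct edge vectors. Cutting along it changes neither $m$ nor $\nu$.
Cutting along an essential saddle connection with holonomy $z$ lowers
$m$ by one, and $d\nu=dz\,d\nu'$. Here $dz$ is the area element of the
plane, and $\nu'$ is the measure for the cut surface. Up to
homeomorphism there are finitely many systems of a given number of
disjoint arcs.

\subsection{Families}

Let $K\subset\R$ be a countable field. A \emph{family} $\cX$ over $K$ is
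given by the following data.
\begin{itemize}
\item A topological type of $(Y,\Sigma)$, the angles at the vertices,
and a nonzero vector $u_e\in K^2$ for each edge $e$.
\item A real vector space $E$, an open polyhedral cone in $E$, and
linear forms $\ell\mapsto\ell_e$ which are positive on this cone, all
defined over $K$.
\item A union of connected components of the space of pairs $(\ell,Y)$,
where $\ell$ lies in the cone and $Y$ has the given type, the given
angles and the edge vectors $w_e=\ell_eu_e$.
\end{itemize}
We impose two conditions for all $\ell$. The edge vectors of each
component of $Y$ add up to zero. The edges pointing in any given
direction have the same total length as those pointing in the opposite
direction.

Let $\cX(\ell)$ be the set of surfaces with parameter $\ell$. For
integers $j\ge0$ put
$$
I_j(A,\ell)=\int_{\cX(\ell)\cap\{a\le A\}}\frac{(A-a)^j}{j!}\,d\nu,
\qquad
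Z(\ell)=\frac14\sum_{e<e'}|w_e\wedge w_{e'}| .
$$
Then $I_j$ is a primitive of $I_{j-1}$ with respect to $A$, and
rescaling the surfaces gives
\begin{equation}\label{eq:homog}
I_j(\lambda^2A,\lambda\ell)=\lambda^{2(m+j)}I_j(A,\ell).
\end{equation}

\begin{Convention}
A parameter $\ell$ is \emph{generic} if it lies on no linear hyperplane
defined over $K$. A \emph{chamber} is a component of the complement of
finitely many such hyperplanes. A function of $(A,\ell)$ is
\emph{piecewise polynomial} if, for some finite set of hyperplanes, it
agrees on each chamber with a polynomial for all generic $\ell$ and all
$A>Z(\ell)$. We denote by $\cV_h$ the $K$-span of the volume products of
genus at most $h$.
\end{Convention}

The main step of the paper is the following theorem, proved in
Section~\ref{s:recursion}.

\begin{theorem}\label{th:bordered}
For a family of rank $m$ and genus $h$, each $I_j$ is piecewise
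polynomial, of degree at most $m+j$ in $A$, with coefficients in
$\cV_h$.
\end{theorem}

\subsection{Volume Estimates}

The next lemma adapts an argument of Masur and Smillie \cite{MS}. Its
constant does not depend on the directions of the edges.

\begin{lemma}\label{lm:bound}
Fix a topological type and $R>0$. There is a constant $C$ such that, for
any prescribed edge vectors of total length at most $R$, the surfaces of
area at most $R$ have measure at most $C$. Those among them which have
an essential saddle connection of length at most $\delta\le1$ have
measure at most $C\delta^2$.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=0$ the components are discs without
interior vertices. Such a disc is determined by its edge vectors and the
combinatorics of a triangulation.

Let $m>0$, and fix $R'$ much larger than $R$ and $1$. Cutting along an
essential saddle connection and using induction, we see that the
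surfaces having one of length at most $\delta\le R'$ have measure
$O(\delta^2)$.

Suppose that $Y$ has no essential saddle connection of length at most
$R'$, and take a component of positive rank. If all its points were
within distance $R'/3$ of $\Sigma$, its relative homology would be
generated by paths of length at most $R'$ between vertices. Tightening
these paths would give a short essential saddle connection. So some
point is far from $\Sigma$, and hence from $\partial Y$.

The immersed disc of radius $\sqrt R$ about this point is not embedded.
Thus $Y$ contains a cylinder of circumference at most $2\sqrt R$. Take
the maximal such cylinder. The saddle connections on its boundary are
short, hence separating, and we cut along them. The new edge vectors are
determined by the old ones and by the topological type of the cut. The
twist and the height of the cylinder range over a set of measure at most
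$R$. The rest of the surface has rank $m-1$ and bounded perimeter, so
induction applies.
\end{proof}

\section{Contacts of Vertices with Edges}\label{s:contacts}

\subsection{Decomposition into Trapezoids}

Fix a family $\cX$. After a change of coordinates in $SL(2,\Q)$ we may
assume that, for generic $\ell$, no sum of distinct edge vectors is a
nonzero vertical vector. Indeed, each sum excludes at most one rational
direction. In particular no edge is vertical.

For generic $\ell$, almost every $Y\in\cX(\ell)$ then has no vertical
saddle connection. On such a surface each vertical ray leaving a vertex
ends in the interior of an edge, since an infinite ray would fill a
subsurface bounded by vertical saddle connections. We call these
segments \emph{gaps}, and orient them upwards.

The gaps cut $Y$ into trapezoids with two vertical sides, one of which
may be reduced to a point. Each vertical side contains exactly one
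vertex and at most two gaps. There are finitely many combinatorial types
of such decompositions, which we call \emph{cells}. In a cell, the
widths of the trapezoids and the lengths of the gaps are linear
functions of the periods. Any periods making all these functions
positive define a surface in the cell. Adding $i\eta$ to the periods,
with $\eta\in N$, preserves the widths and adds $\eta(\sigma)$ to the
length of a gap $\sigma$.

A \emph{contact} $\Lambda$ is the topological type, together with the
angles, of a nonempty set of essential gaps whose lengths coincide as
linear functions of the periods, with $\ell$ ranging over $E$. We denote
this common function by $b_\Lambda$. There are finitely many contacts.

The \emph{wall} $W_\Lambda(\ell)$ is the union, over all cells, of the
faces on which the gaps of $\Lambda$ vanish, while the other gaps and
all the widths are positive. It carries the measure $\nu_\Lambda$
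defined by $d\nu=db_\Lambda\,d\nu_\Lambda$. Put
$$
J_{\Lambda,j}(A,\ell)=
\int_{W_\Lambda(\ell)\cap\{a\le A\}}\frac{(A-a)^j}{j!}\,d\nu_\Lambda .
$$

\subsection{Closing and Opening a Contact}

\begin{lemma}\label{lm:wall}
For every contact with nonempty wall there are a family $\cX'$ over $K$,
of smaller rank and no larger genus, a linear surjection $L:E'\to E$
defined over $K$, and a constant $c\in K$, such that for generic $\ell$
\begin{equation}\label{eq:wall}
J_{\Lambda,j}(A,\ell)=c\int_{L\ell'=\ell}I'_j(A,\ell')\,d\ell' .
\end{equation}
The integral is over the part of the fiber lying in the cone of $\cX'$.
This is a bounded polytope, on which $Z(\ell')\le Z(\ell)$.
\end{lemma}

\begin{proof}
The gaps of $\Lambda$ end at interior points of edges and so subdivide
the edges into pieces. Cut $Y$ along these gaps. Discard the components
consisting of a single trapezoid, and in the other components shrink the
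new vertical edges to points. At a point of the wall this gives a
bordered surface $Y'$ of the same area.

The type and the angles of $Y'$ are determined by $\Lambda$. Its rank is
smaller, because the gaps are essential. Its edges are the pieces of the
old edges, except for the pairs of opposite pieces which bounded the
discarded trapezoids.

Let $\ell'$ consist of $\ell$ and of the lengths of all the pieces, a
piece of $e$ being measured in units of $u_e$. We require that the
pieces of $e$ add up to $\ell_e$, and that the pieces bounding each
component of the cut surface have zero total holonomy. These equations
define $E'$, and positivity of the pieces defines the cone. Both
conditions in the definition of a family are inherited, and
$Z(\ell')\le Z(\ell)$.

A cocycle on $Y$ is the same as a cocycle on the cut surface with
matching values on the two sides of each cut. Hence the periods of $Y$
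with $b_\Lambda=0$ correspond to the pairs ($\ell'$, periods of $Y'$) by
a linear isomorphism over $K$. The function $b_\Lambda$ is not constant
for fixed $\ell$, so $L$ is onto. Moreover
$d\nu_\Lambda=c\,d\ell'\,d\nu'$, with $c\in K$ depending only on
$\Lambda$.

It remains to invert the construction. For almost every $(\ell',Y')$
over a generic $\ell$, the surface $Y'$ has no vertical saddle
connection. Indeed, such a saddle connection gives an arc between
vertices of $Y$ with nonzero vertical holonomy. This arc cannot be
separating, by our choice of coordinates. If it is essential, the
vanishing of its horizontal period is a nontrivial condition on the
hyperplane $b_\Lambda=0$.

Decompose such a $Y'$ into trapezoids. Each corner created by the
shrinking came from one vertex of $Y$, with a vertical edge before it,
after it, or both. These edges must be reinserted, with length zero, in
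the vertical side of the first or of the last trapezoid at that corner.
There is only one way to do this. Now add the discarded trapezoids and
glue as prescribed by $\Lambda$. Finally add $i\tau\eta$ to the periods,
where $\tau>0$ is small and $\eta\in N$ equals $1$ on the gaps of
$\Lambda$. The result is a surface of the original type, with the
original edge vectors. The two constructions are mutually inverse.

Opening the contact needs only a decomposition of $Y'$ into convex
polygons in which the sectors receiving the new edges are angles of
polygons. With auxiliary vertices, such a decomposition exists for every
$Y'$ and persists under small deformations. So the opened surface
depends continuously on $(\ell',Y')$, whether or not $Y'$ has vertical
saddle connections. The pairs whose opening belongs to $\cX$ therefore
form a union of connected components. This is the family $\cX'$.
\end{proof}

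For generic $\ell$, almost every $\ell'$ in \eqref{eq:wall} is generic.
Integration over the bounded fibers of a polyhedral cone over $K$
preserves piecewise polynomials with coefficients in a given $K$-vector
space. We obtain the following.

\begin{corollary}\label{cor:wall}
If Theorem~\ref{th:bordered} holds in ranks less than $m$, then in rank
$m$ each $J_{\Lambda,j}$ is piecewise polynomial, of degree at most
$m+j-1$ in $A$, with coefficients in $\cV_h$.
\end{corollary}

\subsection{Multiple Contacts Are Negligible}

\begin{lemma}\label{lm:double}
Let $\ell_0$ be generic and let $R>0$. Uniformly for generic $\ell$ near
$\ell_0$, the surfaces in $\cX(\ell)$ of area at most $R$ which have one
of the following form a set of measure $O(\tau^2)$ as $\tau\to0$:
\begin{itemize}
\item a saddle connection or a separating gap of length at most $\tau$;
\item two gaps of length at most $\tau$ whose lengths are different
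linear functions.
\end{itemize}
\end{lemma}

\begin{proof}
The holonomy of a separating gap or saddle connection belongs to a
finite list of linear functions of $\ell$ defined over $K$. Each of them
either vanishes identically or stays away from zero near $\ell_0$. So
these arcs are never short. Essential saddle connections are covered by
Lemma~\ref{lm:bound}.

An essential gap has two real parameters: its length and the position of
its endpoint on an edge. Together they are equivalent to one complex
period. If two short gaps have independent classes, cut along both and
apply Lemma~\ref{lm:bound}. Their four parameters range over a set of
measure $O(\tau^2)$.

Otherwise the classes agree up to sign, and both lengths are affine
functions of the same complex period $z$. If their linear parts are
independent, $z$ is confined to a set of area $O(\tau^2)$, and we cut
along one gap. If not, the linear parts agree up to sign, since each has
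derivative $\pm1$ in the imaginary direction. The sum or the difference
of the two lengths then belongs to a finite list of linear functions of
$\ell$ over $K$. For small $\tau$ this function must vanish identically.
Both lengths are positive, so it is the difference that vanishes.
\end{proof}

\section{Shrinking the Boundary}\label{s:shrink}

The surgery of this section generalizes the breaking up of a zero in
\cite{EMZ}.

\begin{lemma}\label{lm:shrink}
Suppose that each boundary component has zero holonomy for all
$\ell\in E$. Then the limit
$$
c_j(\ell)=\lim_{\lambda\to0}I_j(1,\lambda\ell)
$$
exists. It is constant on the chambers of a finite arrangement, and is a
rational combination of volume products of genus at most $h$.
\end{lemma}

\begin{proof}
Each boundary component develops onto a closed polygon in the plane. We
place a chosen vertex of this polygon at the origin. A \emph{cap} is a
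compact connected surface with a map to a large disc about the origin,
with the following properties. One boundary component goes to the
polygon, with the prescribed angles. The other boundary components, if
any, cover the boundary circle of the disc. Away from the vertices of
the first component the map is an immersion.

Take a cap for each boundary component, and a closed flat surface
$\bar Y$, possibly disconnected or empty, with a set $\bar\Sigma$ of
zeroes and marked points. For each outer circle of degree $\kappa$
choose a point of $\bar\Sigma$ of angle $2\pi\kappa$, distinct points
for distinct circles. Remove small cones about these points and glue in
the caps by translations. There are $\kappa$ ways to attach a circle of
degree $\kappa$.

We call these data a \emph{gluing} if the resulting surface $Y$ lies in
$\cX(\lambda\ell)$ for small $\lambda$, and if every closed curve in a
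cap is zero in $H_1(Y,\partial Y\cup\Sigma)$. Then
$$
H_1(Y,\partial Y\cup\Sigma)=H_1(\bar Y,\bar\Sigma),
$$
and the surgery is a translation in period coordinates. It preserves the
measure and changes the area by $O(\lambda^2)$. The genus of $\bar Y$ is
at most $h$. The outer circles separate $Y$, so their number is bounded,
and so are their degrees.

Draw the lines through the edges of a polygon and mark its vertices. A
cap is glued from a bounded number of copies of the faces of this planar
arrangement. So there are finitely many caps, and their list depends
only on the combinatorial type of the arrangement. The directions of the
lines are fixed. Hence this type is determined by the signs of finitely
many linear forms in $\ell$ over $K$.

The surgery is continuous. On a chamber, the gluings therefore form a
fixed finite union of finite covers of products of connected components
of strata. For a product of components $\cH^{(i)}$ of dimensions $d_i$,
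with $\sum d_i=m$, equation \eqref{eq:cone} gives
$$
\int_{a\le1}\frac{(1-a)^j}{j!}\,d\nu
=\frac1{(m+j)!}\prod_i\frac{(d_i-1)!}{2}\Vol\bigl(\cH^{(i)}_1\bigr).
$$
Let $c$ be the corresponding integral over all gluings. We show that
$I_j(1,\lambda\ell)\to c$.

Fix $\delta>0$, and let $\lambda$ be much smaller than $\delta$. Suppose
that $Y\in\cX(\lambda\ell)$ has no essential saddle connection of length
at most $\delta$. Then every path of length at most $\delta$ between
vertices is zero in $H_1(Y,\partial Y\cup\Sigma)$. It follows that the
$\delta/4$-neighborhoods of the boundary components are disjoint and
contain no interior vertex.

The homology of such a neighborhood $U$ is generated by loops shorter
than $\delta$. These loops are homologous to combinations of boundary
components, and so have zero holonomy. Thus the developing map $z$ is
single valued on $U$. Each point of $U$ is joined to the boundary by a
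straight shortest segment, so $|z|$ differs from the distance to the
boundary by $O(\lambda)$. Consequently the set
$\{|z|\le\delta/8\}\subset U$ is a cap. Replacing the caps by cones
exhibits $Y$ as the result of a gluing.

By Lemma~\ref{lm:bound} the remaining surfaces have measure
$O(\delta^2)$, uniformly in $\lambda$. Therefore
$\limsup I_j(1,\lambda\ell)\le c$. Conversely, for small $\lambda$ the
surgery can be performed on any given compact set of gluings. It is
injective there, since the procedure just described recovers the gluing.
Therefore $\liminf I_j(1,\lambda\ell)\ge c$.
\end{proof}

\part{Computing the Siegel--Veech Densities}

\section{The Recursion}\label{s:recursion}

Throughout this section $\cX$ has rank $m$, and we assume
Theorem~\ref{th:bordered} for all smaller ranks.

\subsection{Moving the Vertices}

Assign a velocity $\xi(x)\in\C$ to every vertex $x$. Suppose that for
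some $\dot\ell\in E$ the difference of the velocities along each edge
$e$ equals $\dot\ell_eu_e$. The \emph{motion} defined by $\xi$ adds to
the periods, in time $\tau$, the coboundary of $\tau\xi$. It takes
$\ell$ to $\ell+\tau\dot\ell$, and preserves $\nu$ wherever it is
defined.

By Stokes' theorem the motion changes the area by an amount $q(\tau)$
which depends only on $\xi$, $\ell$ and $\tau$. The derivative
$\dot a=q'(0)$ is linear in $\ell$. Each $b_\Lambda$ changes with a
constant speed $\dot b_\Lambda$, which is a linear form in $\xi$ over
$K$.

\begin{lemma}\label{lm:flux}
Let $\ell$ be generic, $A>Z(\ell)$ and $j\ge1$. As $\tau\downarrow0$
through values for which $\ell+\tau\dot\ell$ is generic,
$$
I_j\bigl(A+q(\tau),\ell+\tau\dot\ell\bigr)-I_j(A,\ell)
=\tau\sum_\Lambda\dot b_\Lambda\,J_{\Lambda,j}(A,\ell)+o(\tau).
$$
\end{lemma}

\begin{proof}
Call a surface in $\cX(\ell)$ \emph{lost} if it cannot be moved forward
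for time $\tau$. Call a surface in $\cX(\ell+\tau\dot\ell)$
\emph{gained} if it cannot be moved backward for time $\tau$. The motion
matches all the other surfaces, preserving the measure and the
integrand. So the left side is the contribution of the gained surfaces
minus that of the lost ones.

Consider the length of the shortest edge, saddle connection, or interior
segment from a vertex to an edge. It changes with bounded speed under
the motion. The surfaces of bounded area on which it is bounded below
form a compact set, as long as $\ell$ stays in a small closed ball.
Hence on a lost or gained surface this length is $O(\tau)$.

Given a short segment from a vertex to an edge, slide its endpoint along
the edge until the segment becomes vertical or meets a vertex. The edges
are not short. So a lost or gained surface has a gap or a saddle
connection of length at most $C_1\tau$. We take $C_1$ larger than every
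$|\dot b_\Lambda|$.

For each cell and each contact in it choose $\eta\in N$ equal to $1$ on
the gaps of the contact. There are finitely many cells, and the widths
are bounded. Hence subtracting $ib\eta$, with $0<b\le C_1\tau$, changes
every gap and the area by at most $C_2\tau$, for some $C_2\ge C_1$.
Apply Lemma~\ref{lm:double} with $C_2\tau$ in place of $\tau$. Outside a
set of measure $O(\tau^2)$, every lost or gained surface has the form
$$
w+ib\eta,\qquad w\in W_\Lambda,\quad 0<b\le C_1\tau .
$$

Given $\epsilon>0$, choose a compact set $\Omega\subset W_\Lambda(\ell)$
carrying all but $\epsilon$ of the integral $J_{\Lambda,1}(A+1,\ell)$.
On $\Omega$ the widths and the gaps outside $\Lambda$ are bounded below.
So for small $\tau$ a small translate of $\Omega$ lies in
$W_\Lambda(\ell+\tau\dot\ell)$. By Corollary~\ref{cor:wall},
$J_{\Lambda,1}$ is given by a polynomial near $(A+1,\ell)$. Hence this
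translate carries all but $2\epsilon$ of the corresponding integral. The
points $w$ outside these compact sets thus contribute $O(\epsilon\tau)$.

Near $\Omega$ the family is the half-space $b_\Lambda>0$. There the
motion gains a layer of thickness $\tau\dot b_\Lambda$ if
$\dot b_\Lambda>0$, and loses a layer of thickness
$\tau|\dot b_\Lambda|$ if $\dot b_\Lambda<0$. Letting $\epsilon\to0$
proves the lemma.
\end{proof}

Let $r_1(\ell),r_2(\ell),\dots$ be the holonomy vectors of the boundary
components. We treat two cases. It suffices to prove
Theorem~\ref{th:bordered} for $j\ge2$, since the other values follow by
differentiation in $A$.

\subsection{Boundary with Nonzero Holonomy}

Suppose that the $r_i$ do not all vanish identically on $E$. Give the
velocity $u$ to the vertices of the $i$-th boundary component, and the
velocity zero to the other vertices. Then $\dot\ell=0$ and
$q(\tau)=\tau\,u\wedge r_i$. Lemma~\ref{lm:flux} gives the following.

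\begin{formula}\label{f:translation}
For the translation of the $i$-th boundary component with velocity $u$,
$$
\bigl(u\wedge r_i(\ell)\bigr)\,I_j(A,\ell)
=\sum_\Lambda\dot b_\Lambda\,J_{\Lambda,j+1}(A,\ell).
$$
\end{formula}

By Corollary~\ref{cor:wall}, for $u\in K^2$ the right side is piecewise
polynomial, of degree at most $m+j$ in $A$, with coefficients in
$\cV_h$. It remains to show that on each chamber it is divisible by the
linear form $u\wedge r_i$. If two of these forms are not proportional,
this follows from unique factorization.

Otherwise all the forms $u\wedge r_i$ are multiples of one nonzero form
$r$ over $K$, and on a chamber $I_j=F/r$ with $F$ a polynomial. Let
$E_0=\ker r$. Every $\dot\ell\in E_0$ comes from a motion, since the
vectors $\dot\ell_eu_e$ add up to zero around each boundary component.
This motion preserves $r$. By Lemma~\ref{lm:flux} and
Corollary~\ref{cor:wall}, the polynomial
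$$
\bigl(\partial_{\dot\ell}+\dot a\,\partial_A\bigr)F
$$
is divisible by $r$.

So the restriction of $F$ to $\R\times E_0$ is constant along all these
vector fields. Choosing $\dot\ell=-\ell$ joins any point $(A,\ell)$ of
$\R\times E_0$ to a point $(A',0)$. By \eqref{eq:homog}, every monomial
of $F$ has odd degree in $\ell$, so $F(A',0)=0$. Therefore $F$ vanishes
on $\R\times E_0$, and $r$ divides $F$. The quotient has coefficients in
$\cV_h$, since $r$ is defined over $K$. This proves
Theorem~\ref{th:bordered} in the first case.

\subsection{Boundary with Zero Holonomy}

Suppose that all $r_i$ vanish on $E$. The boundary components develop
onto closed polygons. Let $a_0(\ell)$ be the sum of their signed areas.
It is a quadratic form over $K$, and we claim that
\begin{equation}\label{eq:iso}
a_0(\ell)\le Z(\ell).
\end{equation}
Concatenate the polygons into one closed polygon. Subdivide its sides so
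that they occur in opposite pairs. If $w_1,w_2,\dots$ are the sides in
order, then $a_0=\frac12\sum_{k<l}w_k\wedge w_l$. Two pairs $\pm w$ and
$\pm w'$ contribute $\pm w\wedge w'$ to $a_0$ if they are interlaced,
and zero otherwise. They contribute $|w\wedge w'|$ to $Z$. This proves
\eqref{eq:iso}.

Give each boundary vertex a velocity equal to its position in the plane,
a chosen vertex of each polygon being at the origin. Keep the interior
vertices fixed. For this homothety $\dot\ell=\ell$ and $\dot a=2a_0$,
and the speeds $\dot b_\Lambda$ are linear forms in $\ell$ over $K$.
Combining Lemma~\ref{lm:flux} with \eqref{eq:homog} gives
\begin{equation}\label{eq:euler}
2(m+j)I_j-2(A-a_0)\,\partial_AI_j
=\sum_\Lambda\dot b_\Lambda(\ell)\,J_{\Lambda,j}(A,\ell),
\qquad A>Z(\ell).
\end{equation}
This use of homogeneity parallels Lasserre's formula for the volume of a
polytope \cite{L}.

By Corollary~\ref{cor:wall} the right side equals
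$\sum_{k<m+j}\beta_k(\ell)(A-a_0)^k$, with piecewise polynomial
$\beta_k$. By \eqref{eq:iso} the equation has no singular point for
$A>Z(\ell)$. So it determines $I_j$ up to a multiple of $(A-a_0)^{m+j}$.
By \eqref{eq:homog} the coefficient of this term is
$$
\lim_{A\to\infty}A^{-m-j}I_j(A,\ell)
=\lim_{\lambda\to0}I_j(1,\lambda\ell)=c_j(\ell).
$$

\begin{formula}\label{f:homothety}
If all boundary components have zero holonomy, then for $A>Z(\ell)$
$$
I_j(A,\ell)=c_j(\ell)\,(A-a_0)^{m+j}
+\sum_{k<m+j}\frac{\beta_k(\ell)}{2(m+j-k)}\,(A-a_0)^k .
$$
\end{formula}

By Lemma~\ref{lm:shrink} this has the required form. In rank zero we are
always in the second case and there are no contacts, so the induction
starts. Theorem~\ref{th:bordered} is proved.\qed

\section{Densities for Closed Surfaces}\label{s:closed}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider the space of surfaces in $\cH$, of arbitrary area, with a
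chosen collection of type $\cC$. Disintegrate $\nu$ with respect to
$dv$. Let $M(A,v)$ be the measure of the part of the fiber over $v$ on
which the area is at most $A$. Suppose that $M$ is a polynomial in $A$
for $A>Z(v)$. Then \eqref{eq:cone} and rescaling show that in the domain
$Z(v)<1$ the measure $\mu_\cC$ has the density
\begin{equation}\label{eq:density}
\rho_\cC(v)=\frac{2\,\partial_AM(1,v)}{\Vol(\cH_1)} .
\end{equation}

Fix $v$, and let $K$ be the field generated by its real coordinates. Cut
the surface along all the $\gamma_i$. The result is a bordered surface
of genus at most $g$, whose type and angles are determined by $\cC$ and
$v$. Its edges are the two sides of the pieces into which the crossings
divide the $\gamma_i$. For the sides of a piece of $\gamma_i$ take
$u_e=\pm v_i$.

Let $\ell$ consist of a number $\lambda$ and of the lengths of the
pieces in these units. We require that the pieces of each $\gamma_i$ add
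up to $\lambda$, and that the edge vectors of each component add up to
zero. The pairs $(\ell,Y)$ which glue back to a surface in $\cH$ form a
family over $K$. Its slice $\lambda=1$ is the set of collections of type
$\cC$ with holonomy $v$, and on this slice $Z(\ell)=Z(v)$.

The slice may have dimension smaller than $2(d-\dim_\C V_\cC)$, for
example because of a nongeneric triple crossing. Then $M=0$. Otherwise
the two systems of coordinates differ by an affine map over $K$, and
$$
M(A,v)=c\int_{\lambda=1}I_0(A,\ell)\,d\ell,\qquad c\in K .
$$
Almost every point of the slice is generic. By
Theorem~\ref{th:bordered}, for $A>Z(v)$ the function $M$ is a polynomial
in $A$ with coefficients in $\cV_g$. Its degree is at most
$d-\dim_\C V_\cC$.

It remains to follow the dependence on $v$. The computation consists of
a number of steps bounded in terms of $\cC$. We list finitely many
topological types, choose the vertical direction from a fixed finite
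list, solve linear equations, list the chambers of arrangements,
integrate polynomials over polytopes, and divide by linear forms. Each
step is a bounded sequence of field operations and sign tests applied to
the coordinates of $v$.

So $V_\cC$ is a finite union of connected semialgebraic sets on each of
which all the tests have the same outcome. On such a set the surgeries
vary continuously with $v$, and hence select the same connected
components. The coefficient of each volume product is then a fixed
rational function over $\Q$. This proves \eqref{eq:main}. The last
assertion of the theorem follows from Example~\ref{ex:H2} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
The measure $\mu_\cC$ is invariant under $SL(2,\R)$, so for $t>0$ the
density depends only on $t$. At the point $v_1=(1,0)$, $v_2=(0,1)$ we
have $K=\Q$. Thus for large $A$
$$
M(A,v)=\sum_{k\le d-2}M_kA^k,\qquad M_k\in\Q+\Q\pi^2+\dots+\Q\pi^{2g}.
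$$
Rescaling this point by $\sqrt t$ multiplies $M_k$ by $t^{d-2-k}$. Now
apply \eqref{eq:density}, and recall that $\Vol(\cH_1)\in\Q\pi^{2g}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
Athreya, Cheung and Masur \cite[Theorem~1.1]{ACM} proved that the number
of holonomy vectors in a fixed disc is square integrable on $\cH_1$. The
multiplicity of a holonomy vector is bounded. Hence the sum of the
measures $\mu_\cC$ over all configurations of pairs is locally finite.

For $0<t<1$ its density is therefore a series of nonnegative polynomials
of degree at most $d-3$, converging in $L^1$ on compact subintervals.
Such a series converges coefficientwise. Reversing the orientation of
$\gamma_2$ gives the case $t<0$.

On almost every surface, saddle connections with equal holonomy are
homologous. To count each vector once, sum over the nonempty subsets of
each homologous collection with alternating signs. For a subset of
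$p_1$ saddle connections with holonomy $v$ and a subset of $p_2$ with
holonomy $w$, we have $Z=p_1p_2|v\wedge w|$. So the same argument
applies for $|v\wedge w|<p^{-2}$.
\end{proof}

\section{Examples}\label{s:examples}

In these examples the densities can also be found directly. We use two
standard facts on lattices in the plane. By \eqref{eq:cone} and the
value $\Vol(\cH_1(0))=\pi^2/3$, the lattices of area $B$ have density
$\zeta(2)B$ with respect to $dB$. The lattices with a chosen primitive
vector $z$ have density $1$ with respect to $dz\,dB$.

\begin{example}\label{ex:H2}
\textbf{Stratum} $\boldsymbol{\cH(2)}$.
Remove from a torus a parallelogram with sides $v,w$ and area $t$, and
identify its opposite sides. We get a surface in $\cH(2)$ with a pair of
closed saddle connections. Let $\cC$ be their configuration. If the
surface has area $A$, the torus has area $B=A+t$.

The parallelogram embeds in the torus exactly when the lattice has no
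nonzero vector in $\Pi=[-1,1]v+[-1,1]w$. This set has area $4t$. Two
independent lattice vectors in $\Pi$ have determinant at most $2t<2B$,
so they form a basis. Three pairwise independent ones would be the sides
of a triangle of area $B/2$ inside a translate of the removed
parallelogram, which is impossible. So $\Pi$ contains at most two
primitive vectors up to sign, and at most one if $A>t$.

For $A>t$ the density of admissible lattices is therefore
$\zeta(2)(A+t)-2t$. In the language of Formula~\ref{f:homothety},
$a_0=-t$, the first term comes from shrinking the hole, and the second
from the contacts of its opposite sides. Since
$\Vol(\cH_1(2))=\pi^4/120$, we get
$$
\rho_\cC=\frac{40(1+t)}{\pi^2}-\frac{480\,t}{\pi^4},\qquad 0<t<1 .
$$

For $t>1$, inclusion--exclusion adds the lattices having a basis in
$\Pi$. Each has four positively oriented bases there. The product of two
variables in $[-1,1]$ has density $-2\log|s|$ with respect to Lebesgue
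measure. So the extra term in $\rho_\cC$ is
$$
\frac{240}{\pi^4}\,t\,G\Bigl(1+\frac1t\Bigr),\qquad
G(x)=\int_{x-1}^1\log s\,\log(x-s)\,ds .
$$
Differentiation gives $G''(x)=-2x^{-1}\log(x-1)$. Hence $\rho_\cC$ is
not rational on any interval in $t>1$. The bound $Z(v)<1$ cannot be
improved in either theorem, and the degree $d-3=1$ is attained.
\end{example}

\begin{example}
\textbf{Tori with marked points.}
Consider an embedded triangle spanned by $v_1,v_2$, with vertices at
three given marked points, and let $t=v_1\wedge v_2>0$ be small. Its
difference set is a hexagon of area $3t$. The same computation gives the
density $1-9t/\pi^2$.

Add two marked points joined by a segment inside the triangle, with
holonomy $w=s_1v_1+s_2v_2$, where $s_1,s_2>0$ and $s_1+s_2<1$. The
possible positions of this segment fill a triangle of area
$\frac t2(1-s_1-s_2)^2$. The density of the new configuration is
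$$
\Bigl(1-\frac{9t}{\pi^2}\Bigr)\,
\frac{\bigl(t-w\wedge v_2-v_1\wedge w\bigr)^2}{2t}.
$$
So for $\dim_\C V_\cC\ge3$ denominators do occur, and ``piecewise
rational'' in Theorem~\ref{th:main} cannot be replaced by ``piecewise
polynomial''.
\end{example}

\end{document}
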